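\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Large topology and sharp resonances]{Large topology and sharp resonances of generic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Convex co-compact Fuchsian groups, Resonances, Essential spectral gap, Selberg zeta function, Teichm\"uller space, Critical exponent}

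\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface whose limit set has dimension $\delta$. Jakobson and Naud conjectured that $X$ has infinitely many resonances in $\{\Re(s)>\delta/2-\epsilon\}$ for every $\epsilon>0$. We prove this with $\epsilon=C\sqrt{\log m/m}$ for a Baire generic surface whose fundamental group has rank $m$. The constant $C$ is universal and nothing is assumed about the geometry, so such surfaces exist arbitrarily close to every large cover of a given surface. The proof combines a discrepancy argument in Teichm\"uller space with a geometric result: every surface of large rank can be cut along an arc with almost no loss of critical exponent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

On a space of infinite volume, waves escape to infinity, and their rates of decay and oscillation are recorded by resonances. Many techniques show that a region contains no resonance. Far fewer show that a region contains one, because the underlying spectral problem is not self-adjoint.

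Throughout the paper, $X=\Gamma\backslash\hh$ is an oriented, non-elementary, convex co-compact hyperbolic surface of infinite area; see \cite{Borthwick} for background. It consists of a compact surface $N$ with geodesic boundary, the Nielsen region, and finitely many funnels. The group $\Gamma$ is free of rank
$$m=1-\chi(X)\geq 2.$$
We write $\Lambda$ for the limit set and $\delta=\delta(X)\in(0,1)$ for its Hausdorff dimension, which is also the critical exponent of $\Gamma$ \cite{Patterson}. The resolvent $(\Delta-s(1-s))^{-1}$ of the positive Laplacian continues meromorphically to $\C$ \cite{MM}, and its poles form the set $\mathcal{R}_X$ of {\it resonances}. The rightmost one is $\delta$. At high frequency the relevant quantity is the {\it essential spectral gap}
$$G(X):=\inf\{\sigma\in\R\ :\ \mathcal{R}_X\cap\{\Re(s)\geq\sigma\}\ \text{is finite}\}.$$
Jakobson and Naud \cite{JN} conjectured that $G(X)=\delta/2$.

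Upper bounds for $G(X)$ are due to Naud \cite{Naud1} and Bourgain--Dyatlov \cite{BD1,BD2}, with recent quantitative progress by Cohen--Dyatlov \cite{CD} and Soares \cite{Soares}. Our subject is the lower bound. After Guillop\'e and Zworski \cite{GZ} found strips with infinitely many resonances, Jakobson and Naud \cite{JN} proved the following.
\begin{itemize}
\item One has $G(X)\geq\frac{\delta}{2}-\delta^2$.
\item If $\delta>\frac12$ and $\Gamma$ lies in an arithmetic lattice, then $G(X)\geq\frac{\delta}{2}-\frac14$.
\end{itemize}
We know of no published improvement. The first bound never exceeds $\frac1{16}$ and is negative for $\delta>\frac12$. The second stays below $\frac14$.

Jakobson, Naud and Soares \cite{JNS} proposed to look for sharp resonances on covers of large degree. For congruence covers of prime level $p$ with $\delta>\frac34$, they found at least $\frac{p-1}{2}$ resonances with $\Re(s)\geq\delta-\frac34-\epsilon$. In the other direction, Calder\'on, Magee and Naud \cite{CMN} showed that a large random cover is unlikely to have a new resonance in a given compact subset of $\{\Re(s)>\delta/2\}$. Related optimality statements appear in \cite{Moy} for covers of Anosov surfaces and in \cite{McKenzie} for graphs. The results of \cite{JNS,CMN} concern a bounded range of frequencies on each cover, so they say nothing about $G$. We show here that large topology also forces sharp resonances at arbitrarily high frequency on a single surface, with the conjectured constant.

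\subsection{Surfaces of large topological type}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary and $m=1-\chi(\Sigma)\geq2$. Its Teichm\"uller space $\T(\Sigma)$ is the space of marked convex co-compact hyperbolic structures on the interior of $\Sigma$. Boundary lengths are not prescribed, so $\T(\Sigma)$ is a manifold of dimension $3m-3$. A property holds for {\it generic} $X$ if it holds on a countable intersection of dense open sets. Here is the main result.

\begin{thm}\label{main}
There is a universal constant $C>0$ such that for every $\Sigma$ and for generic $X\in\T(\Sigma)$,
$$G(X)\geq\frac{\delta(X)}{2}-C\sqrt{\frac{\log m}{m}}.$$
\end{thm}

A cover of degree $n$ has the same exponent as its base and rank at least $n+1$. Since $\delta$ is continuous on Teichm\"uller space, we obtain a statement about {\it every} cover, abelian and congruence covers included.

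\begin{cor}\label{covers}
There is a universal constant $C'>0$ with the following property. Let $\widetilde X\to X$ be a connected cover of degree $n\geq2$. Then every neighbourhood of $\widetilde X$ in its Teichm\"uller space contains surfaces with infinitely many resonances in
$$\Big\{\Re(s)>\frac{\delta(X)}{2}-C'\sqrt{\frac{\log n}{n}}\Big\}.$$
\end{cor}

\begin{itemize}
\item The error in Theorem \ref{main} is uniform over the whole of Teichm\"uller space. It does not depend on $\delta$, the systole, the boundary lengths or the number of funnels.
\item If a bound $G\leq\sigma$ holds on a neighbourhood of a surface $X$, then $\sigma\geq\delta(X)/2-C\sqrt{\log m/m}$. Thus no surface of large rank has an essential gap that is stable under deformation and appreciably better than the conjectured one.
\item The theorem persists under constraints. For generic $X$ in any smooth submanifold of $\T(\Sigma)$ of codimension $q$, it holds with $C$ replaced by $C(1+q/\delta(X))$; see \S 6.
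\item We do not prove the full lower bound $G(X)\geq\delta/2$. The error is positive for each fixed $\Sigma$, and the result concerns Baire generic surfaces, rather than almost every surface or an explicit one.
\end{itemize}

\subsection{Cutting along arcs}

Theorem \ref{main} follows from two independent results. The first bounds $G(X)$ from below whenever many generators can be removed at little cost. Schottky bases are recalled in \S 2.

\begin{thm}\label{analytic}
Let $\M\subset\T(\Sigma)$ be a smooth submanifold of codimension $q\geq0$. For generic $X\in\M$ the following holds. Let $\gamma_1,\dots,\gamma_m$ be any Schottky basis for $X$, let $1\leq K\leq m-1$, and let $\delta'$ be the critical exponent of $\langle\gamma_{K+1},\dots,\gamma_m\rangle$. Then
$$G(X)\geq\frac{\delta}{2}-\Big(\frac12+\delta\Big)\Big(\delta-\delta'+\frac qK\Big)-\frac{2\delta}{K}.$$
\end{thm}

The second says that generators can always be removed cheaply. By an {\it arc} we mean a smooth simple path in $N$ which meets $\partial N$ transversally and exactly at its two endpoints.

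\begin{thm}\label{geometric}
There is a universal constant $C_0>0$ such that every $X$ contains a non-separating arc $a$ for which the subgroup $\pi_1(N\setminus a)$ of $\Gamma$ has critical exponent at least
$$\delta-C_0\frac{\log m}{\delta m}.$$
\end{thm}

Exponents of subsurfaces have been studied by Aougab, Clay and Hamed \cite{ACH}, who give a positive lower bound depending on the topology and the boundary length, and by Basmajian and Parlier \cite{BP}. What we need is a loss which tends to zero with the rank, whatever the boundary length.

\medskip
Let us describe the proof. If $G(X)<\sigma$, the sum of $e^{-i\xi l}$ over closed geodesics of length $l$ close to $L$ is $O(T^\delta e^{\sigma L})$ at high frequencies $|\xi|\leq T$. The argument of \cite{JN} exhibits a value of size $e^{\delta L/2}$ by averaging over $\xi$. It needs $T\approx e^{\delta L}$ in order to tell the geodesics apart, and this causes the loss $\delta^2$.

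We tell geodesics apart by the {\it gradients} of their lengths in Teichm\"uller space. Consider a geodesic which crosses each of $K$ arcs exactly once, at roughly equal time intervals. The gradient of its length records its position at each crossing. Knowing these positions to precision $e^{-L/K}$ determines the geodesic, so $T\approx e^{2L/K}$ is almost enough. Theorem \ref{geometric} provides arcs for which such geodesics have nearly full entropy.

The use of a positive definite mean square is taken from \cite{JN}. The gain from many parameters is analogous to that in lower bounds for half-space discrepancy in high dimension \cite{Alexander,BC}. Averaging traces over a family of systems was used by Naud \cite{Naud2} for circle extensions of Anosov maps, where infinitely many parameters are available.

\section{Schottky groups and the explicit formula}

This section collects the standard facts used later. In \S\S 2--4, constants may depend on the surface and on all fixed parameters, but not on $L$, on $\xi$ or on the geodesic.

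\subsection{Schottky bases and length functions}

Let $\D_1,\dots,\D_{2m}\subset\C$ be open discs centred on $\R$ with disjoint closures, and set $\bar j=j+m \bmod 2m$. A {\it Schottky basis} is a tuple $\gamma_1,\dots,\gamma_m\in PSL_2(\R)$ such that, for some such discs and with $\gamma_{\bar j}=\gamma_j^{-1}$,
$$\gamma_j(\widehat{\C}\setminus\overline{\D_{\bar j}})=\D_j.$$
Up to conjugation, $\Gamma$ is generated by a Schottky basis \cite{Button}. A cyclically reduced word $\gamma_j\cdots\gamma_k$ has its attracting fixed point in $\D_j$ and its repelling fixed point in the different disc $\D_{\bar k}$. Tuples close to $(\gamma_1,\dots,\gamma_m)$ define points of $\T(\Sigma)$, and this map is a submersion.

Write $|\gamma|=d(i,\gamma i)$, and let $l(\gamma)$ be the translation length. The orbit map embeds the Cayley tree quasi-isometrically in $\hh$. Hence
\begin{equation}\label{additive}
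|\gamma\gamma'|=|\gamma|+|\gamma'|+O(1),\qquad l(\gamma)=|\gamma|+O(1),
\end{equation}
the first for products without cancellation and the second for cyclically reduced words. The word length of a non-trivial cyclically reduced $\gamma$ is $O(l(\gamma))$.

The letter $\cc$ denotes a non-trivial conjugacy class of $\pi_1(\Sigma)$, that is, an oriented closed geodesic which need not be primitive. Its length is $l_\cc$, and $l^\sharp_\cc$ is the length of the underlying primitive geodesic. By the prime orbit theorem \cite{Lalley},
\begin{equation}\label{count}
\#\{\cc\ :\ l_\cc\leq L\}=O(e^{\delta L}).
\end{equation}

A {\it smooth family} $X_t$ is given by a smooth map $t\mapsto(\gamma_1(t),\dots,\gamma_m(t))$, defined near $0\in\R^d$, whose value at $0$ is a Schottky basis.

\begin{lem}\label{derivatives}
For a smooth family there is a neighbourhood of $0$ on which, for all multi-indices $\beta$ and all $\cc$,
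$$|\partial^\beta l_\cc(t)|\leq C_\beta\, l_\cc(0).$$
\end{lem}

\begin{proof}
Let $g=(g_1,\dots,g_m)$ range over a small ball in $PSL_2(\C)^m$ around the Schottky basis, and set $g_{\bar j}=g_j^{-1}$. For $k\neq\bar j$ we still have $g_j(\overline{\D_k})\subset\D_j$. Moreover $\log g_j'(z)$ has a bounded holomorphic branch for $z\in\D_k$ which is real for real $g$ and $z$.

A cyclically reduced word of length $n$ starting with $g_j$ maps $\overline{\D_j}$ into $\D_j$. It has a unique fixed point there, which is attracting and depends holomorphically on $g$. For real $g$ its multiplier is $e^{-l_\cc}$. By the chain rule, $l_\cc$ extends holomorphically to the ball, where it is $O(n)=O(l_\cc(0))$. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Zero-free regions and sums over closed geodesics}

Fix $\varphi\in C_0^\infty(-2,2)$ with $\varphi\geq0$ and $\varphi=1$ on $[-1,1]$. Set
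$$S_X(\xi,L):=\sum_\cc\frac{l^\sharp_\cc}{1-e^{-l_\cc}}\,\varphi(l_\cc-L)\,e^{-i\xi l_\cc}.$$
By Lemma \ref{derivatives} the sum is locally finite in $X$, so it is continuous on $\T(\Sigma)$. The next estimate is from \cite{JN}; we recall its short proof.

\begin{propo}\label{explicit}
Let $\sigma>G(X)$ and $0<\tau_0<\tau$. For $L\geq1$ and $e^{\tau_0L}\leq|\xi|\leq e^{\tau L}$,
$$S_X(\xi,L)=O\big(e^{(\sigma+\delta\tau)L}\big).$$
\end{propo}

\begin{proof}
The Selberg zeta function $Z$ is entire, and for $\Re(s)>\delta$,
$$\frac{Z'}{Z}(s)=\sum_\cc\frac{l^\sharp_\cc\, e^{-sl_\cc}}{1-e^{-l_\cc}}.$$
Apart from non-positive integers, its zeros are the resonances \cite{PP}. So it has finitely many zeros in a half-plane slightly larger than $\{\Re(s)\geq\sigma\}$. Decreasing $\sigma$, we may assume that $\sigma<2$ and that no zero lies on $\{\Re(s)=\sigma\}$.

By Guillop\'e--Lin--Zworski \cite{GLZ}, in any vertical strip we have $\log|Z(s)|\leq C(1+|\Im(s)|)^\delta$. The Borel--Carath\'eodory inequality, applied to discs centred on $\{\Re(s)=2\}$, then gives $Z'/Z=O(|\Im(s)|^\delta)$ for $\sigma\leq\Re(s)\leq2$ and $|\Im(s)|$ large.

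Put $\Psi(s)=\int e^{(s-i\xi)x}\varphi(x-L)\,dx$. In this strip, for every $n$,
$$\Psi(s)=O\big(e^{L\Re(s)}(1+|\Im(s)-\xi|)^{-n}\big).$$
By Fourier inversion, $S_X(\xi,L)=\frac{1}{2\pi i}\int_{\Re(s)=2}\frac{Z'}{Z}\Psi\,ds$. Move the contour to $\{\Re(s)=\sigma\}$. The new integral is $O(|\xi|^\delta e^{\sigma L})$. The residues are $O(e^{\delta L}|\xi|^{-n})$, which is negligible for $n$ large.
\end{proof}

\section{Gradients of lengths and irregularities of the length spectrum}

We now show that if many geodesics have well separated gradients, then $S$ is large at a moderate frequency on a nearby surface. Nothing is assumed about the other geodesics.

\begin{propo}\label{discrepancy}
Let $X_t$ be a smooth family and $\delta=\delta(X_0)$. Fix $h\leq\delta$, $\lambda>0$ and
$$\tau>2\lambda+\delta-h.$$
Let $L$ be large enough. Suppose that $\A$ is a set of at least $e^{hL}$ primitive classes such that, for all $\cc\neq\cc'$ in $\A$,
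$$|\nabla l_\cc(0)-\nabla l_{\cc'}(0)|\geq e^{-\lambda L},$$
and such that $|l_\cc(0)-L|\leq1$ for all $\cc\in\A$. Then there exist $t$ and $\xi$ with $|t|\leq e^{-\lambda L}$ and $e^{\lambda L}\leq|\xi|\leq e^{\tau L}$ for which
$$|S_{X_t}(\xi,L)|\geq\tfrac12e^{hL/2}.$$
\end{propo}

The proof takes up this section. Define $\varepsilon>0$ by $3\varepsilon=\tau-(2\lambda+\delta-h)$, and set
$$R=e^{(\lambda+\varepsilon)L},\qquad T=e^{\tau L},\qquad\text{so that}\quad R^2/T=e^{-(\delta-h+\varepsilon)L}.$$
We abbreviate $l_\cc=l_\cc(0)$ and $b_\cc=\nabla l_\cc(0)$.

\subsection{Linearization}

For $(\xi,\eta)\in\R\times\R^d$ with $|\xi|\leq T$ and $|\eta|\leq R$, define
$$F(\xi,\eta)=\begin{cases}S_{X_{\eta/\xi}}(\xi,L)&\text{if }|\xi|\geq R^2,\\0&\text{otherwise,}\end{cases}
\qquad e_\cc(\xi,\eta)=e^{-i(\xi l_\cc+\eta\cdot b_\cc)}.$$
The parameter $t=\eta/\xi$ satisfies $|t|\leq1/R$. So it suffices to prove that $\max|F|\geq\frac12e^{hL/2}$.

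By Lemma \ref{derivatives}, only classes in $\B=\{\cc:|l_\cc-L|\leq3\}$ contribute to $F$, and $\#\B=O(e^{\delta L})$ by (\ref{count}). For $\cc\in\B$ set
$$w_\cc(t)=\frac{l^\sharp_\cc(t)\,\varphi(l_\cc(t)-L)}{1-e^{-l_\cc(t)}},\qquad Q_\cc(t)=l_\cc(t)-l_\cc-b_\cc\cdot t.$$
Then $F=\sum_{\cc\in\B}a_\cc e_\cc$, where $a_\cc=0$ for $|\xi|<R^2$ and otherwise
$$a_\cc(\xi,\eta)=w_\cc(\eta/\xi)\,e^{-i\xi Q_\cc(\eta/\xi)}.$$

Lemma \ref{derivatives} gives $\partial^\beta w_\cc=O(L^{|\beta|+1})$. It also gives $Q_\cc=O(L|t|^2)$ and $\nabla Q_\cc=O(L|t|)$, and it bounds each higher derivative of $Q_\cc$ by $O(L)$. For $|\xi|\geq R^2$ and every $\beta$, including $\beta=0$, it follows that
$$R^{|\beta|}\,\partial_\eta^\beta\big(\xi Q_\cc(\eta/\xi)\big)=O(LR^2/|\xi|).$$
Therefore, for all $|\xi|\leq T$ and $|\eta|\leq R$,
\begin{align}
R^{|\beta|}\,\partial_\eta^\beta a_\cc&=O(L^{|\beta|+1}),\label{symbol}\\
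a_\cc-w_\cc(0)&=O\big(L^2\min(1,R^2/|\xi|)\big).\label{constant}
\end{align}

\subsection{Proof of Proposition \ref{discrepancy}}

Let $\omega(x)=\max(0,1-|x|)$. Choose $\psi\in C_0^\infty(\R^d)$, supported in the unit ball, with $\psi\geq0$, $\widehat\psi\geq0$ and $\int\psi=1$. We take inner products with respect to the probability measure
$$d\mu=\omega(\xi/T)\,\psi(\eta/R)\,\frac{d\xi\,d\eta}{TR^d}.$$
Since $\widehat\omega\geq0$,
\begin{equation}\label{positive}
\langle e_\cc,e_{\cc'}\rangle=\widehat\omega\big(T(l_\cc-l_{\cc'})\big)\,\widehat\psi\big(R(b_\cc-b_{\cc'})\big)\geq0.
\end{equation}

For $\cc_0\in\A$, let $\B(\cc_0)$ be the set of $\cc\in\B$ with $|b_\cc-b_{\cc_0}|<\frac12e^{-\lambda L}$. These sets are pairwise disjoint. Hence there is $\A'\subset\A$, of cardinality $M\geq\frac12\#\A$, such that
$$\#\B(\cc_0)\leq2\,\#\B/\#\A=O(e^{(\delta-h)L})\quad\text{for all }\cc_0\in\A'.$$
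Fix $\cc_0\in\A'$. We split $\langle F,e_{\cc_0}\rangle=\sum_\cc\langle a_\cc e_\cc,e_{\cc_0}\rangle$ into two parts.
\begin{itemize}
\item If $\cc\notin\B(\cc_0)$, then $R|b_\cc-b_{\cc_0}|\geq\frac12e^{\varepsilon L}$. Integrating by parts $n$ times in $\eta$ and using (\ref{symbol}), the corresponding term is $O(L^{n+1}e^{-n\varepsilon L})$. For $n>\delta/\varepsilon$, these terms add up to $o(1)$.
\item If $\cc\in\B(\cc_0)$, we replace $a_\cc$ by $w_\cc(0)$. Integrating (\ref{constant}) against $\mu$ gives an error $O(L^3R^2/T)$ for each term. These errors add up to $O(L^3e^{-\varepsilon L})=o(1)$.
\end{itemize}
The remaining terms $w_\cc(0)\langle e_\cc,e_{\cc_0}\rangle$ are non-negative by (\ref{positive}). The one with $\cc=\cc_0$ equals $w_{\cc_0}(0)\geq L-1$. Thus for $L$ large,
$$\Re\,\langle F,e_{\cc_0}\rangle\geq1\quad\text{for all }\cc_0\in\A'.$$

Finally, let $H=\sum_{\cc_0\in\A'}e_{\cc_0}$. By (\ref{positive}), the separation hypothesis and the rapid decay of $\widehat\psi$,
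$$\|H\|^2_{L^2(\mu)}\leq M+O(M^2e^{-n\varepsilon L})\leq2M.$$
Hence $M\leq|\langle F,H\rangle|\leq\sqrt{2M}\,\max|F|$, and $\max|F|\geq\sqrt{M/2}\geq\frac12e^{hL/2}$. \qed

\section{Separated geodesics and existence of sharp resonances}

In this section we construct sets $\A$ to which Proposition \ref{discrepancy} applies, and we prove Theorem \ref{analytic}.

\subsection{Recovering a geodesic from the gradient of its length}

Fix a Schottky basis and $1\leq K\leq m-1$. Let $\Gamma'=\langle\gamma_{K+1},\dots,\gamma_m\rangle$, with critical exponent $\delta'$. For $\ell$ large, set
$$\mathcal{W}_\ell=\{u\in\Gamma'\ :\ \ell-1<|u|\leq\ell\}.$$
To $\uu=(u_1,\dots,u_K)\in\mathcal{W}_\ell^K$ we attach the cyclically reduced word
$$\gamma_\uu=\gamma_1u_1\,\gamma_2u_2\cdots\gamma_Ku_K.$$
Each of the letters $\gamma_1,\dots,\gamma_K$ occurs exactly once. So these words are primitive and pairwise non-conjugate. By (\ref{additive}), their lengths are $l_\uu=K\ell+O(1)$.

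We use the coordinates
$$(Y_1,\dots,Y_m)\in\mathfrak{sl}_2(\R)^m\longmapsto(e^{Y_1}\gamma_1,\dots,e^{Y_m}\gamma_m)$$
and a fixed Euclidean norm. Let $v_\uu$ be the gradient of $l_\uu$ at the origin. Lemma \ref{derivatives} gives $|v_\uu|=O(\ell)$.

\begin{lem}\label{separation}
There is $c>0$, independent of $\ell$, such that $|v_\uu-v_{\uu'}|\geq ce^{-\ell}$ whenever $\uu\neq\uu'$.
\end{lem}

\begin{proof}
Indices $j$ are taken in $\{1,\dots,K\}$, modulo $K$. Let $\gamma^{(j)}=\gamma_ju_j\gamma_{j+1}\cdots u_{j-1}$ be the cyclic permutation of $\gamma_\uu$ which starts with $\gamma_j$. Let $x_j$ and $y_j$ be its attracting and repelling fixed points. Its lift to $SL_2(\R)$ with positive trace is $\cosh(l_\uu/2)I+\sinh(l_\uu/2)H_j$, where
$$H_j=\frac{1}{x_j-y_j}\begin{pmatrix}x_j+y_j&-2x_jy_j\\2&-x_j-y_j\end{pmatrix}.$$
Replacing $\gamma_j$ by $e^{Y}\gamma_j$ replaces $\gamma^{(j)}$ by $e^Y\gamma^{(j)}$. Differentiating the trace shows that the differential of $l_\uu$ in the variable $Y_j$ is
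$$Y\mapsto\operatorname{tr}(YH_j),$$
a classical formula (see \cite{Goldman}). So $H_j$ is a fixed linear function of $v_\uu$.

The points $x_j$ and $y_j$ lie in different discs. Hence the entries of $H_j$ are bounded, and $(H_j)_{21}$ is bounded away from $0$. We have $x_j=(1+(H_j)_{11})/(H_j)_{21}$. Using primes for the objects attached to $\uu'$, we deduce
\begin{equation}\label{lipschitz}
|x_j-x_j'|\leq C|v_\uu-v_{\uu'}|.
\end{equation}

Now choose $j$ with $u_j\neq u_j'$, and write $u_j=pw$ and $u_j'=pw'$ with $p$ the longest common prefix. Then $x_j=g(z)$ and $x_j'=g(z')$, where
$$g=\gamma_jp,\qquad z=w(x_{j+1}),\qquad z'=w'(x_{j+1}').$$
The point $z$ lies in the disc of the first letter of $w$, or in $\D_{j+1}$ if $w$ is empty. The same holds for $z'$ and $w'$. These two discs are different, so $|z-z'|$ is bounded below. If $(g_{21},g_{22})$ is the second row of $g$, then
$$|x_j-x_j'|=\frac{|z-z'|}{|g_{21}z+g_{22}|\,|g_{21}z'+g_{22}|}.$$
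The squares of the entries of $g$ add up to $2\cosh|g|$, and $|g|\leq\ell+O(1)$ by (\ref{additive}). Since $z$ and $z'$ are bounded, the denominator is $O(e^{\ell})$. Together with (\ref{lipschitz}) this proves the lemma.
\end{proof}

\begin{cor}\label{family}
Let $\M$ be a submanifold of codimension $q$ through $X$, and let $\varepsilon>0$. There is a smooth family $X_t\in\M$ with $X_0=X$ which admits, for arbitrarily large $L$, a set $\A$ as in Proposition \ref{discrepancy} with
$$h=\delta'-\frac qK-2\varepsilon,\qquad\lambda=\frac1K+\varepsilon.$$
\end{cor}

\begin{proof}
Near the origin, the preimage of $\M$ in $\mathfrak{sl}_2(\R)^m$ is a submanifold of codimension $q$. Let $V$ be its tangent space. Parametrize it by $t\in\R^d$, with differential at $0$ an isometry onto $V$. Then $\nabla l_\uu(0)$ is identified with the orthogonal projection of $v_\uu$ to $V$.

The Poincar\'e series of $\Gamma'$ diverges at $\delta'-\varepsilon/2$. Hence $\#\mathcal{W}_\ell\geq e^{(\delta'-\varepsilon)\ell}$ for arbitrarily large $\ell$. By Lemma \ref{separation}, the bound $|v_\uu|=O(\ell)$ and a volume count, at most $O((\ell e^\ell)^q)$ of the $v_\uu$ project into any ball of $V$ of radius $e^{-\ell}$. A maximal subfamily with $e^{-\ell}$-separated projections therefore has at least
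$$c'\ell^{-q}e^{(K(\delta'-\varepsilon)-q)\ell}$$
elements, for some $c'>0$. A fixed proportion of them have lengths in a single interval $[L-1,L+1]$ with $L=K\ell+O(1)$. For $\ell$ large, these form the required set.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}

For rational numbers $\kappa$ and $0<\tau_0<\tau$, and an integer $n\geq1$, let $\mathcal{F}(\kappa,\tau_0,\tau,n)$ be the set of $X\in\M$ such that
$$|S_X(\xi,L)|\leq e^{\kappa L}\quad\text{whenever }L\geq n\text{ and }e^{\tau_0L}\leq|\xi|\leq e^{\tau L}.$$
These sets are closed in $\M$, so their boundaries in $\M$ are closed and nowhere dense. A generic $X$ lies on none of these countably many boundaries. Fix such an $X$: it is an interior point of every set $\mathcal{F}$ which contains it.

Choose a Schottky basis, $K$ and $\varepsilon>0$, and take $X_t$, $h$ and $\lambda$ from Corollary \ref{family}. Choose rational numbers
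$$0<\tau_0<\lambda,\qquad\tau>2\lambda+\delta-h,\qquad\kappa>G(X)+\delta\tau.$$
By Proposition \ref{explicit}, $X$ belongs to $\mathcal{F}(\kappa,\tau_0,\tau,n)$ for some $n$. Hence so does $X_t$ for all small $t$. Proposition \ref{discrepancy} then gives $\frac12e^{hL/2}\leq e^{\kappa L}$ for arbitrarily large $L$, so $\kappa\geq h/2$. Taking the infimum over $\kappa$ and $\tau$ yields
$$G(X)\geq\frac h2-\delta(2\lambda+\delta-h)=\frac\delta2-\Big(\frac12+\delta\Big)(\delta-h)-2\delta\lambda.$$
It remains to let $\varepsilon\to0$. \qed

\section{Patterson's eigenfunction and large subsurfaces}

This section is devoted to Theorem \ref{geometric}. From here on, the constants $c,C,c_1,C_1,\dots$ are positive and {\it universal}. We cut off a power of Patterson's eigenfunction along an arc and use it as a test function. The gain is proportional to $m$, while a well chosen arc costs only about $\log m$.

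\subsection{Preliminary Lemmas}

Assume $\infty\notin\Lambda$, and let $P(z,\zeta)=\Im(z)/|z-\zeta|^2$. By \cite{Patterson} there is a non-zero finite measure $\nu$ on $\Lambda$ such that
$$\phi(z)=\int P(z,\zeta)^\delta\,d\nu(\zeta)$$
is $\Gamma$-invariant. It satisfies $\Delta\phi=\delta(1-\delta)\phi$, where $\Delta=-\dv\nabla$. Set
$$\rho=\phi^{1/\delta},\qquad W=1-|\nabla\log\rho|^2,$$
and normalize $\nu$ so that $\min_N\rho=1$. The function $\rho$ is the analogue of the conformal factor studied by Nayatani \cite{Nayatani}. The equation for $\phi$ gives, for real $\sigma$,
\begin{equation}\label{pde}
\dv\nabla\log\rho=\delta W-1,\qquad\Delta\rho^\sigma=\big(\sigma(1-\sigma)-\sigma(\delta-\sigma)W\big)\rho^\sigma.
\end{equation}

Let $\nu_z$ be the probability measure $P(z,\cdot)^\delta\nu/\phi(z)$. The vector $\nabla\log\rho(z)$ is the $\nu_z$-average of the unit vectors $\nabla\log P(z,\zeta)$. The squared distance between two of these is $4P(z,\zeta)P(z,\zeta')(\zeta-\zeta')^2$. Therefore $|\nabla\log\rho|\leq1$ and
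\begin{equation}\label{variance}
W(z)=2\iint P(z,\zeta)P(z,\zeta')(\zeta-\zeta')^2\,d\nu_z(\zeta)\,d\nu_z(\zeta')\in[0,1].
\end{equation}

The preimage $\widetilde N\subset\hh$ of $N$ is the convex hull of $\Lambda$. Let $z_r$, $r\geq0$, be the outward normal ray from a point $z_0\in\partial\widetilde N$. For $\zeta\in\Lambda$, the angle $\vartheta$ at $z_0$ between this ray and the direction of $\zeta$ is at least $\pi/2$. Hence
$$\frac{P(z_r,\zeta)}{P(z_0,\zeta)}=\frac1{\cosh r-\cos\vartheta\sinh r}\in[e^{-r},2e^{-r}].$$
Combining this with (\ref{variance}), we obtain
\begin{equation}\label{funnel}
e^{-r}\leq\frac{\rho(z_r)}{\rho(z_0)}\leq2e^{-r},\qquad\tfrac14e^{-2r}\leq\frac{W(z_r)}{W(z_0)}\leq16e^{-2r}.
\end{equation}
We write $N_r$ for the $r$-neighbourhood of $N$ in $X$. In the funnels the area element is $\cosh r\,dr$ times arc length on $\partial N$. In particular $W$ is integrable.

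\begin{lem}\label{mass}
For $0<\sigma\leq1$ we have $\int_X\rho^{2\sigma}W\geq cm/\delta$.
\end{lem}

\begin{proof}
Let $|\partial N|$ be the total boundary length. Integrating the first identity of (\ref{pde}) and using Gauss--Bonnet,
$$\delta\int_{N_r}W=\operatorname{Area}(N_r)+\int_{\partial N_r}\partial_r\log\rho\geq2\pi(m-1)+|\partial N|(\sinh r-\cosh r).$$
Thus $\int_XW\geq2\pi(m-1)/\delta$. On $N$ we have $\rho\geq1$. On each normal ray, (\ref{funnel}) shows that $\int_0^\infty\rho^{2\sigma}W\cosh r\,dr\geq cW(z_0)$, while $\int_0^\infty W\cosh r\,dr\leq16W(z_0)$. So $\int_X\rho^{2\sigma}W$ is at least a universal multiple of $\int_XW$.
\end{proof}

Given an arc $a$, let $\widehat a$ be its union with the outward normal rays at its two endpoints, and define its cost by
$$\mathcal{E}_\sigma(a)=\int_{\{d(\cdot,\widehat a)\leq1\}}\rho^{2\sigma}.$$
The next lemma is a form of the classical principle that a positive supersolution makes a quadratic form non-negative. The test function does not decay in the funnels, and this is what allows $\sigma\leq\frac12$.

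\begin{lem}\label{criterion}
Let $0<\sigma<\delta$, and assume that
$$\sigma(\delta-\sigma)\int_X\rho^{2\sigma}W>2\mathcal{E}_\sigma(a).$$
Then the fundamental group of some component of $N\setminus a$ has critical exponent at least $\sigma$.
\end{lem}

\begin{proof}
Let $U=\min(1,d(\cdot,\widehat a))$. Since $\sigma(\delta-\sigma)W\leq1$,
$$\int_X\rho^{2\sigma}\big(|\nabla U|^2-\sigma(\delta-\sigma)WU^2\big)\leq2\mathcal{E}_\sigma(a)-\sigma(\delta-\sigma)\int_X\rho^{2\sigma}W<0.$$
So there is a component $X'$ of $X\setminus\widehat a$ with
\begin{equation}\label{negative}
\int_{X'}\rho^{2\sigma}|\nabla U|^2<\sigma(\delta-\sigma)\int_{X'}\rho^{2\sigma}WU^2.
\end{equation}
Let $\Gamma'\simeq\pi_1(X')$ be the stabilizer of a component of the preimage of $X'$ in $\hh$. Suppose that its critical exponent is less than $\sigma$. Then
$$f(z)=\sum_{\gamma\in\Gamma'}\big(\cosh d(z,\gamma i)\big)^{-\sigma}$$
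converges locally uniformly with all its derivatives, and defines a positive function on $X'$. In polar coordinates,
$$\big(\Delta-\sigma(1-\sigma)\big)(\cosh r)^{-\sigma}=\sigma(\sigma+1)(\cosh r)^{-\sigma-2}.$$
Hence $\Delta f\geq\sigma(1-\sigma)f$. By (\ref{pde}), the quotient $v=f/\rho^\sigma$ satisfies
\begin{equation}\label{super}
\dv(\rho^{2\sigma}\nabla v)=f\Delta\rho^\sigma-\rho^\sigma\Delta f\leq-\sigma(\delta-\sigma)W\rho^{2\sigma}v.
\end{equation}

We need the behaviour of $v$ at infinity. Recall that
$$\cosh d(x+iy,x'+iy')=\frac{(x-x')^2+y^2+y'^2}{2yy'}.$$
It follows that $y^{-\sigma}f$ extends as a smooth positive function near every point of $\R\setminus\Lambda$, and so does $\rho/y$. Changing coordinates at $\infty$, we see that $v$ extends smoothly and positively to $\overline{\hh}\setminus\Lambda$. The part of $X'$ in the funnels is a finite union of pieces which lift to relatively compact subsets of $\overline{\hh}\setminus\Lambda$. So the hyperbolic norm of $\nabla\log v$ is $O_X(e^{-r})$ on $X'\cap\partial N_r$.

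Multiply (\ref{super}) by $U^2/v$ and integrate by parts over $X'\cap N_r$. There is no boundary term on $\widehat a$, where $U=0$. The boundary term on $\partial N_r$ is $O_X(e^r\cdot e^{-2\sigma r}\cdot e^{-r})$, which tends to $0$. Moreover
$$\nabla v\cdot\nabla(U^2/v)=2U\,\nabla U\cdot\nabla\log v-U^2|\nabla\log v|^2\leq|\nabla U|^2.$$
Letting $r\to\infty$ contradicts (\ref{negative}).
\end{proof}

\subsection{An arc of small cost}

A path in $N$ with endpoints on $\partial N$ is {\it essential} if it is not homotopic, with fixed endpoints, to a path in $\partial N$. Equivalently, its lifts join distinct components of $\partial\widetilde N$.

\begin{lem}\label{surgery}
Every neighbourhood of an essential path contains an essential arc.
\end{lem}

\begin{proof}
Among essential paths in general position in the given open neighbourhood, take one with the fewest double points. If it has a double point, write it as $\alpha_1\alpha_2\alpha_3$, where $\alpha_2$ is the loop based at that point. After smoothing, both $\alpha'=\alpha_1\alpha_3$ and $\alpha''=\alpha_1\alpha_2^{-1}\alpha_3$ have fewer double points, so neither is essential. But $\alpha_1\alpha_2\alpha_3$ is homotopic to $\alpha'(\alpha'')^{-1}\alpha'$, a contradiction.
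\end{proof}

\begin{lem}\label{cheap}
There is an essential arc $a$ such that $\mathcal{E}_\sigma(a)\leq C(\log m+1/\sigma)$ for all $0<\sigma\leq1$.
\end{lem}

\begin{proof}
Since $\Delta\phi>0$, the minimum of $\rho$ on $N$ is attained on $\partial N$. Choose coordinates in which a minimum point lifts to $i$, its boundary geodesic lifts to the unit half-circle $\beta$, and $\widetilde N$ lies below $\beta$. Then $\rho(i)=1$ and $\Lambda\subset[-1,1]$. Let $\Gamma_\beta$ be the cyclic stabilizer of $\beta$. Let $b$ be the minimum of $1$ and the length of the closed geodesic $\Gamma_\beta\backslash\beta$.

By Jensen's inequality,
$$\rho(z)=\Big(\int\Big(\frac{P(z,\zeta)}{P(i,\zeta)}\Big)^{\delta}d\nu_i(\zeta)\Big)^{1/\delta}\leq2\int P(z,\zeta)\,d\nu_i(\zeta).$$
The vertical maximal function of the Poisson integral of a probability measure is in weak $L^1$, with a universal bound \cite[Chapter~III]{Stein}. So there is a set $E\subset[-\frac12,\frac12]$ of measure at least $\frac12$ such that
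\begin{equation}\label{good}
\rho(x+iy)\leq C_1\quad\text{for all }x\in E\text{ and }y>0.
\end{equation}

Put $y_0=c_1b/m$, with $c_1\leq\frac14$ to be chosen, and consider
$$\Omega=\{x+iy\ :\ x\in E,\ y_0\leq y\leq2y_0\}.$$
This set lies below $\beta$ and has hyperbolic area at least $1/(4y_0)$. Its orthogonal projection to $\beta$ has universally bounded diameter, so each $\Gamma_\beta$-orbit meets it in at most $C/b$ points. Its image in $\Gamma_\beta\backslash\hh$ thus has area at least $m/(4Cc_1)$. Fix $c_1$ so small that this exceeds $\operatorname{Area}(N)=2\pi(m-1)$.

For $z\in\Omega$, let $J_z$ be the vertical segment from $\beta$ down to $z$. The area comparison leaves two possibilities.
\begin{itemize}
\item Some $z\in\Omega$ is not in $\widetilde N$. Then an initial part of $J_z$ runs inside $\widetilde N$ from $\beta$ to another component of $\partial\widetilde N$.
\item We have $\Omega\subset\widetilde N$, and $z'=\gamma z$ for some $z,z'\in\Omega$ and $\gamma\in\Gamma\setminus\Gamma_\beta$. By convexity, $J_{z'}\cup\gamma J_z$ joins $\beta$ to $\gamma\beta\neq\beta$ inside $\widetilde N$.
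\end{itemize}
In both cases we obtain an essential path $\alpha$ contained in the projection of at most two segments $J_z$. By (\ref{good}), $\rho\leq e^2C_1$ on the $2$-neighbourhood of $\alpha$.

This neighbourhood has area at most $C\log m$. Indeed, the part of $J_z$ where $y\leq b$ has length at most $\log(m/c_1)$. The remaining part is empty unless $b<1$. In that case it projects into the $\log(1/b)$-neighbourhood of a closed geodesic of length $b$, so its $2$-neighbourhood has area at most $2b\sinh(\log(1/b)+2)\leq e^2$.

By Lemma \ref{surgery}, there is an essential arc $a$ within distance $1$ of $\alpha$. The $1$-neighbourhood of $a$ contributes at most $C\log m$ to $\mathcal{E}_\sigma(a)$. By (\ref{funnel}), the $1$-neighbourhoods of the two rays contribute at most $C\sum_{k\geq0}e^{-2\sigma k}$, which is bounded by a universal multiple of $1/\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{geometric}}

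Let $a$ be the arc of Lemma \ref{cheap}, and set
$$\sigma=\delta-\frac{C_0}{2}\,\frac{\log m}{\delta m}.$$
If $\sigma<\delta/2$, the bound in the theorem is negative and any non-separating arc will do. Otherwise, Lemmas \ref{mass} and \ref{cheap} give
$$\sigma(\delta-\sigma)\int_X\rho^{2\sigma}W\geq\frac{cC_0}{4}\,\frac{\log m}{\delta},\qquad\mathcal{E}_\sigma(a)\leq C\,\frac{\log m}{\delta}.$$
For $C_0$ large enough, Lemma \ref{criterion} provides a component $N'$ of $N\setminus a$ with exponent at least $\sigma$.

If $a$ is non-separating, we are done. If $a$ separates, the other component is not a disc, because $a$ is essential. It therefore contains a non-separating arc $a'$ of $N$. The group $\pi_1(N\setminus a')$ contains $\pi_1(N')$, so $a'$ has the required property. \qed

\section{Surfaces of large rank}

We now combine Theorems \ref{analytic} and \ref{geometric}. Set $\theta=\sqrt{\log m/m}$.

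\begin{lem}\label{iterate}
Suppose that $1\leq K\leq m/2$ and $4C_0K\theta^2/\delta\leq\delta/2$. Then $X$ has a Schottky basis for which the exponent $\delta'$ of $\langle\gamma_{K+1},\dots,\gamma_m\rangle$ satisfies
$$\delta-\delta'\leq4C_0K\theta^2/\delta.$$
\end{lem}

\begin{proof}
Cut $N$ along the arc given by Theorem \ref{geometric}. The resulting surface embeds, as a homotopy equivalence, in the cover of $X$ associated with its fundamental group. It is therefore isotopic to the Nielsen region of that cover, which is convex co-compact of rank $m-1$. We may apply the theorem again, and slide the endpoints of the new arc along the boundary so that they lie on $\partial N$.

Make $K$ cuts in this way. By induction, each cut is applied to a surface of rank at least $m/2+1$ and exponent at least $\delta/2$. So it lowers the exponent by at most $4C_0\theta^2/\delta$. We obtain $K$ disjoint arcs whose complement is connected and has exponent at least $\delta-4C_0K\theta^2/\delta$.

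Add $m-K$ disjoint arcs which cut this complement into a disc. Straighten all $m$ arcs to geodesics orthogonal to $\partial N$, and extend them through the funnels. These geodesics are disjoint and have distinct endpoints at infinity. A lift of their complement is a fundamental domain bounded by $2m$ geodesics. After a conjugation placing $\infty$ in the interior of its ideal boundary, the side pairings form a Schottky basis. Those attached to the last $m-K$ arcs generate the fundamental group of the complement of the first $K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\M$ have codimension $q$, and let $X\in\M$ satisfy the conclusion of Theorem \ref{analytic}. We prove that
\begin{equation}\label{final}
G(X)\geq\frac\delta2-C\Big(1+\frac q\delta\Big)\theta.
\end{equation}
Theorem \ref{main} is the case $q=0$. Put $C_2=\max(16C_0,6)$.

If $\delta<C_2\theta$, take any Schottky basis and $K=1$. Since $\delta'\geq0$, Theorem \ref{analytic} gives $G(X)\geq\frac\delta2-\frac72\delta-\frac32q$, which implies (\ref{final}).

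If $\delta\geq C_2\theta$, take $K=\lceil\delta/\theta\rceil\leq2\delta/\theta$. Since $\theta\leq\frac16$, we have $K\leq2/\theta=2\theta m/\log m\leq m/2$. Also
$$4C_0K\theta^2/\delta\leq8C_0\theta\leq\delta/2.$$
Lemma \ref{iterate} therefore gives a Schottky basis with $\delta-\delta'\leq8C_0\theta$, and Theorem \ref{analytic} yields
$$G(X)\geq\frac\delta2-12C_0\theta-\frac{3q}{2\delta}\theta-2\theta.$$
This proves (\ref{final}). \qed

\medskip
We close with a comment on the limits of the method. With $d$ parameters and frequencies up to $T$, one can expect to distinguish only about $T^{d+1}$ geodesics. This suggests that the argument of \S 3 cannot by itself bring the error below $\delta^2/(3m-2)$, and that the inequality $G(X)\geq\delta/2$ for a fixed topological type needs a further idea. Whether Theorem \ref{main} holds for Lebesgue almost every surface is also left open.

\end{document}
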